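\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\begin{document}

\title[Uniform Asymptotics of the Partition Function]
{Uniform Asymptotics of the Partition Function of a Random Matrix Model near an Arbitrary Potential}
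\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the partition function $Z_N(V)$ of the Hermitian matrix model, up to a factor $1+o(1)$, when $N\to\infty$ and $V$ tends to an arbitrary confining real analytic potential $V_0$. No relation between the two limits is assumed, and $V_0$ may have any number of cuts and singular points of all types and orders. The results are (1) a formula for $Z_N(V)$ in terms of universal local tau functions, with an explicit constant, which covers all double scaling limits and all regimes between them; (2) a Tracy-Widom formula with an unrestricted argument and an error estimate, for one-cut potentials whose density vanishes quadratically in the bulk; (3) the exact range of validity of the formula of Bleher and Its for the critical quartic family. That formula was proved for $t-1=O(N^{-2/3})$. We show that it holds along a sequence $t\to1$ if and only if $\max(1-t,0)=o(N^{-1/2})$, and we find the factor which corrects it beyond this range.
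\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $V$ be a real analytic function on the line such that
\begin{equation}\label{growth}
V(x)/\log|x|\to\infty,\qquad |x|\to\infty,
\end{equation}
and let
\begin{equation}\label{ZN}
Z_N(V)=\int_{\R^N}\prod_{k<l}(\lambda_k-\lambda_l)^2\prod_{k=1}^Ne^{-NV(\lambda_k)}d\lambda_k
\end{equation}
be the partition function of the corresponding matrix model. To leading order $\log Z_N(V)$ is $-N^2F(V)$, where $F(V)$ is the weighted energy of the equilibrium measure. We study the remaining factor,
\begin{equation}\label{Zhat}
\wh Z_N(V)=\frac{e^{N^2F(V)}}{(2\pi)^NN!}\,Z_N(V).
\end{equation}
Its asymptotics is known for regular $V$ (the definitions are recalled in Section \ref{phases}), but it breaks down near a singular potential, that is, at a phase transition. For the family
\begin{equation}\label{quartic}
V(z;t)=\frac{z^4}{4t^2}+\Big(1-\frac2t\Big)z^2,
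\end{equation}
which is singular at $t=1$, Bleher and Its \cite[Theorem 9.1]{BI2} proved that
\begin{equation}\label{BI}
\frac{Z_N(t)}{Z_N^{\rm Gauss}Z_N^{\rm reg}(t)}=F_{TW}(x)\big(1+O(N^{-1/3+\epsilon})\big),\qquad x=2^{2/3}N^{2/3}(t-1),
\end{equation}
as long as $x$ is bounded. Here $Z_N^{\rm Gauss}=Z_N(z^2)$, the factor $Z_N^{\rm reg}(t)$ is continued analytically from $t>1$, and $F_{TW}$ is the Tracy-Widom distribution function. They also posed the problem of describing $Z_N$ for general families passing through a singular potential.

We solve this problem up to a factor $1+o(1)$, for all real analytic potentials and without any scaling assumption. Our results are as follows.
\begin{enumerate}
\item\label{r1} For every $V_0$ and every sequence $V=V_N\to V_0$, converging at any rate,
\begin{equation}\label{main0}
\wh Z_N(V)\sim{\mathcal C}\prod_{x_j\in\supp\mu_0}\wh\tau(\Phi_j)\;\sum_{\mathbf n}e^{-\cQ(\mathbf n-\mathbf N)}\prod_{E_i=\{x_j\}}\wh\tau_{n_i}(\Phi_j)
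\end{equation}
(Theorem \ref{main}). The $x_j$ are the end-points and the singular points of the equilibrium measure $\mu_0$ of $V_0$, and the last product is over the singular points outside its support. Each $\Phi_j$ is given by finitely many parameters, which are read off from the equilibrium measure of $V$. The functions $\wh\tau$, $\wh\tau_n$ are universal. The sum is a theta series over the filling numbers, and ${\mathcal C}$ is an explicit constant.
\item\label{r2} At a quadratic zero of the density the local factor is $F_{TW}(s)e^{\max(-s,0)^3/12}$, with an explicit $s$ which need not be bounded. If $V_0$ is one-cut and has no other kind of singular point, the relative error in (\ref{main0}) is $O(N^{-1/3}+\|V-V_0\|^{1/2})$ (Theorem \ref{TW}).
\item\label{r3} As $N\to\infty$ and $t\to1$, the left side of (\ref{BI}) is asymptotic to $F_{TW}(x)$ if and only if $\max(1-t,0)=o(N^{-1/2})$. Beyond this range it acquires an explicit elementary factor. For bounded $x$ the error is $O(N^{-1/3})$, and this order is exact (Theorem \ref{range}).
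\end{enumerate}

For a fixed regular $V$, result (\ref{r1}) is known. The one-cut case is due to Ercolani and McLaughlin \cite{EM}, Bleher and Its \cite{BI2}, and Borot and Guionnet \cite{BG1}; see \cite{BWW}, \cite{Ch} for the constant. The multi-cut case is due to Shcherbina \cite{S}, Borot and Guionnet \cite{BG2}, Claeys, Grava and McLaughlin \cite{CGM}, and Charlier, Fahs, Webb and Wong \cite{CFWW}. We use these results to fix the constant ${\mathcal C}$. For singular potentials the closest work after \cite{BI2} is that of Dai, Du and Lu \cite{DDL}. They treat even one-cut potentials with singular end-points, along one deformation which is assumed to be one-cut regular, for bounded nonnegative values of the scaling variable. Double scaling limits of the correlation kernels were found in \cite{BI1}, \cite{CK}, \cite{CV}, \cite{C1}, \cite{Mo}. The birth of a cut was analyzed at the physical level of rigor in \cite{E}, and special deformations for which the new cut holds a growing number of eigenvalues were studied in \cite{BLM}. The unitary analog of (\ref{quartic}) was analyzed on both sides of the transition in \cite{BDJ}.

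The point of (\ref{main0}) is that the parameters of $\Phi_j$ may grow at arbitrary and unrelated rates. Thus gaps and cuts may open on several scales and at several points at once. Since only convergence of $V_N$ is assumed, the formula describes, along subsequences, every sequence in a compact set of polynomials of a given even degree. It plays for (\ref{ZN}) the role which the theorem of Chester, Friedman and Ursell \cite{CFU} plays for coalescing saddle points. We do not obtain higher order terms, and we obtain a rate of convergence only in the situation of result (\ref{r2}).

The usual Riemann-Hilbert (RH) approach \cite{DKMVZ} would require the asymptotics of the Painlev\'e model problems in all directions of their parameter spaces. We avoid this as follows. First we estimate the orthogonal polynomials directly, using the discretization of the equilibrium measure familiar from weighted approximation \cite{T}. This gives their strong asymptotics (compare \cite{T}, \cite{DY} for varying weights on an interval). Then we use the orthogonal polynomials as a local parametrix for the model problems. This is enough to show that $\log\wh Z_N-\sum_j\log\wh\tau(\Phi_j)$ is equicontinuous in $V$, up to a small gluing term. The gluing term is of the kind studied in \cite{Be}, \cite{CGL}. Several cuts are handled by summing over the filling numbers, as in \cite{BDE}, \cite{E}, \cite{S}, \cite{BG2}.

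The paper is organized as follows. In Sections \ref{phases} and \ref{tau} we define the local phases $\Phi_j$ and the tau functions. Section \ref{estimates} contains the estimates for the orthogonal polynomials, with one proof deferred to Appendix \ref{app}. In Section \ref{onecut} we derive the deformation equation and settle the one-cut case. Section \ref{general} is devoted to result (\ref{r1}), and Section \ref{beyond} to results (\ref{r2}) and (\ref{r3}).

\section{Local Phases of the Equilibrium Measure}\label{phases}

For a signed measure $\sigma$ we write $\sigma(\psi)=\int\psi\,d\sigma$ and
\[
\cE(\sigma)=-\iint_{x\ne y}\log|x-y|\,d\sigma(x)d\sigma(y).
\]
The equilibrium measure $\mu$ minimizes $\cE(\sigma)+\sigma(V)$ over nonatomic probability measures, and $F(V)$ is the minimum. Set
\[
g(z)=\int\log(z-x)\,d\mu(x),\qquad \phi=\tfrac12(V+\ell)-g,\qquad U=2\Re\phi\big|_{\R}.
\]
The constant $\ell$ is such that $U\ge0$ on $\R$ and $U=0$ on $\supp\mu$. By \cite{DKM},
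\begin{equation}\label{Q}
\begin{gathered}
\phi'(z)^2=Q(z):=\frac{V'(z)^2}4-\int\frac{V'(z)-V'(x)}{z-x}\,d\mu(x),\\
d\mu(x)=\frac1\pi\sqrt{\max(-Q(x),0)}\,dx .
\end{gathered}
\end{equation}

Fix a potential $V_0$, and mark the corresponding objects by the subscript $0$. The set $E=\{U_0=0\}$ has finitely many components $E_1<\dots<E_p$. Each of them is either an interval $[a_i,b_i]$ of $\supp\mu_0$ or a point. Let $x_j$ be the zeros of $Q_0$ on $E$ and $m_j$ their multiplicities. They are of three kinds \cite{DKMVZ}, \cite{KM}:
\begin{itemize}
\item the {\it end-points} $a_i,b_i$, where $m_j\equiv1\pmod 4$;
\item {\it interior points} of the intervals, where $m_j\equiv0\pmod4$;
\item the {\it isolated points} of $E$, where $m_j\equiv2\pmod4$.
\end{itemize}
The potential $V_0$ is called regular if all $m_j=1$, and singular otherwise. Our only assumption will be the following.

\medskip
{\it Hypothesis C.} The real analytic potentials $V=V_N$ satisfy (\ref{growth}) uniformly in $N$ and converge to $V_0$ locally uniformly on $\R$. They are analytic in a fixed complex neighborhood of $E$ and converge to $V_0$ uniformly there.
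\medskip

For polynomials of the same degree as $V_0$ this means that the coefficients converge.

Choose thin convex complex neighborhoods $\Omega_i$ of $E_i$, symmetric about $\R$ and with disjoint closures, and put $\Omega=\bigcup\Omega_i$. We require that $V_0$ be analytic on $\overline\Omega$ and that $Q_0$ have no zeros there except the $x_j$. Let $\Delta_i\subset\Omega_i$ be closed intervals containing $E_i$ in their interior, and $\Delta=\bigcup\Delta_i$. By $\|\cdot\|$ we denote the supremum norm on $\Omega$.

By the domination principle \cite{ST}, the functions $2\Re g-\ell$ of two potentials differ by at most the supremum of the difference of the potentials over the two supports. Under Hypothesis C the supports are uniformly bounded. Hence $U\to U_0$ locally uniformly, and
\begin{equation}\label{Ulow}
U(x)\ge c\log(2+|x|)
\end{equation}
outside any fixed neighborhood of $E$, for large $N$. In particular $\mu$ is also the equilibrium measure of $V$ on $\Delta$.

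Until the end of Section \ref{onecut} we therefore work in a local setting. The potential $V_0$ has to be defined only near $\overline\Omega$, equilibrium measures are taken on $\Delta$, and $V$ runs over a small ball $\cB$ around $V_0$ in the space of bounded analytic functions on $\Omega$ which are real on $\R$. Constants do not depend on $N$ or on $V\in\cB$.

\begin{lem}\label{lip}
For $V,\wt V\in\cB$,
\begin{equation}\label{stab}
\cE(\mu-\wt\mu)+\mu(\wt U)+\wt\mu(U)\le C\|V-\wt V\|^2 .
\end{equation}
The function $Q$ is Lipschitz in $V$, uniformly on compact subsets of $\Omega$. So is $\phi$, up to the real axis, outside small discs around the $x_j$.
\end{lem}

\begin{proof}
Integration of $\wt U-U$ against $\mu-\wt\mu$ gives
\[
2\cE(\mu-\wt\mu)+\mu(\wt U)+\wt\mu(U)=(\mu-\wt\mu)(\wt V-V).
\]
All terms on the left are nonnegative. For $\sigma$ of mass zero on $\Delta$, the Fourier representation of the energy gives $|\sigma(\psi)|\le C\|\psi\|_{C^1(\Delta)}\cE(\sigma)^{1/2}$. This proves (\ref{stab}) and shows that $\mu(\psi)$ is Lipschitz in $V$ for smooth $\psi$. Hence $Q$ is Lipschitz, and so is $g$ at a nonreal point. The constant $\ell$ is Lipschitz by the domination principle. It remains to use $\phi'=\sqrt Q$.
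\end{proof}

The next lemma is the versal deformation theorem for a zero of a quadratic differential, see \cite{HM}. We include the short proof.

\begin{lem}\label{normal}
There is a disc $D_j$ around $x_j$ such that for $V\in\cB$,
\begin{equation}\label{nf}
Q(z)=q_j(f_j(z))\,f_j'(z)^2\quad\text{in } D_j,\qquad f_j(x_j)=0,\quad f_j'(x_j)=1.
\end{equation}
Here $f_j$ is conformal and real on $\R$, and $q_j$ is a real polynomial of degree $m_j$. Both are Lipschitz in $V$, and $q_j$ is a monomial for $V=V_0$.
\end{lem}

\begin{proof}
Write $m=m_j$. For $V_0$ take as $f_j$ a multiple of $\big(\int_{x_j}^z\sqrt{Q_0}\big)^{2/(m+2)}$, and use it as a coordinate $w$ in a disc. Then $Q_0\,dz^2=cw^mdw^2$. Consider the analytic map $(f,q)\mapsto q(f)f'^2$ with values in $H^\infty$, where $f=w+O(w^2)$, $f'\in H^\infty$ and $\deg q\le m$. Its differential at $(w,cw^m)$ is
\[
(v,\delta q)\mapsto cw^{m-1}(mv+2wv')+\delta q .
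\]
It is invertible, because for $h\in w^2H^\infty$ the equation $mv+2wv'=h$ has the unique solution $v=\frac12\int_0^1s^{m/2-1}h(sw)\,ds$. Now apply the inverse function theorem and Lemma \ref{lip}. Reality follows from local uniqueness.
\end{proof}

Put $N_i=N\mu(\Delta_i)$. These numbers need not be integers. If $x_j\in E_i$ is not a left end-point, we define the {\it local phase} at $x_j$ by
\begin{equation}\label{Phi}
\Phi_j(\zeta)=N\phi(f_j^{-1}(\zeta))\pm\pi i\sum_{l>i}N_l,\qquad \pm\Im\zeta>0 .
\end{equation}
At a left end-point, $\Phi_j$ is by definition the local phase of $V(-x)$ at $-x_j$.

We have $\Phi_j'^{\,2}=N^2q_j$, and all zeros of $q_j$ are close to $0$. Therefore $\Phi_j$ continues to infinity in each half-plane. At an end-point, an interior point and an isolated point, respectively, it has a convergent expansion
\begin{equation}\label{series}
\sum_{k\le(m_j+1)/2}t_k\zeta^{k+1/2},\qquad
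\pm i\sum_{k\le m_j/2+1}t_k\zeta^k,\qquad
\sum_{k\le m_j/2+1}t_k\zeta^k-N_i\log\zeta .
\end{equation}
The $t_k$ are real and the leading one is positive. There is no constant in the first series and no logarithm in the second one because $\Phi_{j+}=-\Phi_{j-}$ on the image of $\supp\mu$.

By a {\it phase} we mean any series $\Phi$ of this form for which $\Phi'^2$ is a polynomial. We denote by $\theta$ the sum of its terms with nonnegative powers of $\zeta$, the logarithm excluded. The symbol $\res$ stands for the coefficient of $\zeta^{-1}$ in an expansion at infinity.

\section{Local Tau Functions}\label{tau}

Let $\sigma_2,\sigma_3$ be the Pauli matrices, and put
\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad B[A]=\tr(A^{-1}A'\sigma_3).
\]
Consider an end-point or an interior point of multiplicity $m$, and let $\gamma=\pi/(m+2)$. At an end-point we call the negative half-axis the {\it band}, we take the rays $\arg\zeta=\pm(\pi-\gamma)$, and we set
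\[
M_*(\zeta)=\zeta^{-\sigma_3/4}\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix}.
\]
At an interior point the band is $\R$, we take also the rays $\arg\zeta=\pm\gamma$, and we set $M_*=I$ for $\Im\zeta>0$ and $M_*=J^{-1}$ for $\Im\zeta<0$. All contours are oriented from left to right. The model RH problem is the following.
\begin{enumerate}
\item $\Psi$ is analytic off $\R$ and the rays, and bounded on bounded sets.
\item The jump $\Psi_-^{-1}\Psi_+$ equals $J$ on the band, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on the rest of $\R$, and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ on the rays.
\item $G:=\Psi e^{\theta\sigma_3}\sim(I+G_1\zeta^{-1}+G_2\zeta^{-2}+\dots)M_*$ as $\zeta\to\infty$.
\end{enumerate}
These are the problems for the real pole-free solutions of the Painlev\'e I hierarchy, and for the Hastings-McLeod solution and its higher analogs. The jumps are constant. Hence the rays can be bent freely, and $\Psi'\Psi^{-1}$ and $\delta\Psi\,\Psi^{-1}$ are polynomials, where $\delta$ is a derivative in the parameters. Following Jimbo, Miwa and Ueno \cite{JMU}, we define $\tau(\theta)$ by
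\begin{equation}\label{JMU}
\delta\log\tau=-\res\big(\delta\theta\,B[G]\big).
\end{equation}
The following standard identity will be used twice. In it $\oint$ is either $\res$ or an integral over a closed curve.

\begin{lem}\label{cocycle}
Let invertible matrix functions $A,Z$ depend on parameters. Put
\[
\omega(\delta)=\oint\tr(A^{-1}A'\,\delta Z\,Z^{-1}),\qquad
\Lambda(A)=\oint\tr\big((\delta_1A\,A^{-1})'\,\delta_2A\,A^{-1}\big).
\]
Then $d\omega(\delta_1,\delta_2)=\Lambda(AZ)-\Lambda(A)-\Lambda(Z)$.
\end{lem}

\begin{proof}
Let $a=A^{-1}A'$, $\eta_k=A^{-1}\delta_kA$ and $\xi_k=\delta_kZ\,Z^{-1}$. Then $\delta_ka=\eta_k'+[a,\eta_k]$, $\delta_1\xi_2-\delta_2\xi_1=[\xi_1,\xi_2]$ and $\delta_k(AZ)(AZ)^{-1}=A(\eta_k+\xi_k)A^{-1}$. After an integration by parts both sides are equal to
\[
\oint\tr\Big(\eta_1'\xi_2-\eta_2'\xi_1+a\big([\eta_1,\xi_2]+[\xi_1,\eta_2]+[\xi_1,\xi_2]\big)\Big).\qedhere
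\]
\end{proof}

Call $\theta$ {\it regular} if $\theta'=\zeta^{1/2}h(\zeta)$ at an end-point, or $\theta'=\pm ih(\zeta)$ at an interior point, with a polynomial $h$ which is positive on $\R$. The regular $\theta$ form a convex cone.

\begin{prop}\label{tauprop}
The model problem is uniquely solvable for every $\theta$. Equation (\ref{JMU}) has a unique solution such that for every regular $\theta$, as $\kappa\to\infty$,
\begin{equation}\label{norm}
\tau(\kappa\theta)=\big(1+O(\kappa^{-1})\big)\times
\begin{cases}(\kappa h(0))^{-1/24}&\text{at an end-point},\\ 1&\text{at an interior point}.\end{cases}
\end{equation}
\end{prop}

\begin{proof}
At an end-point, an affine change of $\zeta$ reduces the problem to the one whose solvability for all real parameters is proved in \cite[Section 2.1]{C2}.

At an interior point we follow \cite[Section 5]{DKMVZ}. The problem is Fredholm of index zero, so it suffices to show that a solution with $G=O(1/\zeta)$ vanishes. Collapse the rays onto $\R$. Then $GM_*^{-1}$ turns into a function $Y=O(1/\zeta)$ with
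\[
Y_+=Y_-\begin{pmatrix}0&-e^{-2\theta_+}\\e^{2\theta_+}&1\end{pmatrix}\quad\text{on }\R .
\]
The Hermitian part of the jump is ${\rm diag}(0,1)$, and $\int Y_+Y_-^*=0$ by Cauchy's theorem. So the second column of $Y_-$ and the first column of $Y_+$ vanish. By the jump relation the second column of $Y_+$ extends to an entire function. It is bounded for $-\gamma\le\arg\zeta\le\pi$ and is $O(e^{-c|\zeta|^3})$ on $\arg\zeta=-\gamma$. By Carlson's theorem it vanishes, and then $Y=0$.

The solution depends analytically on $\theta$. Apply Lemma \ref{cocycle} with $A=G$ and $Z=e^{-\theta\sigma_3}$. The integrands of $\Lambda(\Psi)$ and $\Lambda(Z)$ are polynomials, and that of $\Lambda(G)$ is $O(\zeta^{-3})$. Thus the form (\ref{JMU}) is closed on the convex set of all $\theta$, and it defines $\tau$ up to a factor.

Let $\theta$ stay in a compact set of regular functions, and consider the problem for $\kappa\theta$. The rays can be moved into the region $\Re\theta<0$. At an interior point they can also be detached from the origin, so all $G_k$ are exponentially small in $\kappa$. At an end-point $\theta=t_1\zeta^{3/2}+t_2\zeta^{5/2}+\dots$ with $t_1=\frac23h(0)$, and we insert the Airy parametrix at $0$. By the asymptotics of ${\rm Ai}$ and ${\rm Ai}'$, its mismatch with $M_*$ is
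\[
I+\frac{i}{72\kappa\theta}\begin{pmatrix}0&5\zeta^{-1/2}\\7\zeta^{1/2}&0\end{pmatrix}+O(\kappa^{-2}).
\]
Taking the principal part at $0$ we obtain, coefficient by coefficient,
\begin{gather*}
GM_*^{-1}=I+\frac{i}{72\kappa t_1}\begin{pmatrix}0&5\zeta^{-2}-5t_2t_1^{-1}\zeta^{-1}\\7\zeta^{-1}&0\end{pmatrix}+O(\kappa^{-2}),\\
\kappa B[G]=-\frac{5t_2}{72t_1^2}\,\zeta^{-3/2}+\frac1{24t_1}\,\zeta^{-5/2}+O(\kappa^{-1}).
\end{gather*}
Regular $\theta$ have no term $\zeta^{1/2}$. Hence
\[
d\log\big[(\kappa t_1)^{1/24}\tau(\kappa\theta)\big]=O(\kappa^{-2})\,d\kappa+O(\kappa^{-1})\,d\theta .
\]
In both cases the limit as $\kappa\to\infty$ exists and does not depend on $\theta$. We choose the free factor so that (\ref{norm}) holds.
\end{proof}

At an isolated point $\theta$ is a polynomial of even degree. There we set $\tau_0=1$ and
\begin{equation}\label{taun}
\tau_n(\theta)=\frac1{(2\pi)^nn!}\int_{\R^n}\prod_{k<l}(\zeta_k-\zeta_l)^2\prod_{k=1}^ne^{-2\theta(\zeta_k)}d\zeta_k .
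\end{equation}
The universal functions in (\ref{main0}) are
\begin{equation}\label{tauhat}
\wh\tau(\Phi)=\tau(\theta)\,e^{-\res\theta\Phi'},\qquad \wh\tau_n(\Phi)=\tau_n(\theta)\,e^{-\res\theta\Phi'} .
\end{equation}

We return to end-points and interior points. For large $\zeta$ put $\wh\Psi=\Psi e^{\Phi\sigma_3}$. At an end-point $\wh\Psi M_*^{-1}$ tends to a unipotent matrix at infinity. From now on we multiply $\Psi$ on the left by its inverse, which does not affect (\ref{JMU}). Then $\wh\Psi=(I+O(1/\zeta))M_*$ in both cases. Expanding the polynomial $\tr(\Psi^{-1}\Psi')^2=\tr(\wh\Psi^{-1}\wh\Psi'-\Phi'\sigma_3)^2$, we find
\begin{equation}\label{stress}
2\Phi'B[\wh\Psi]=\tr(\wh\Psi'\wh\Psi^{-1})^2+\text{a polynomial}.
\end{equation}

\begin{prop}\label{tauhatprop}
We have
\begin{equation}\label{dtau}
\delta\log\wh\tau=\res\Big(\delta\Phi\,\big(\Phi'-B[\wh\Psi]\big)\Big).
\end{equation}
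The substitution $\Phi(\zeta)\to\Phi(\kappa\zeta+\zeta_0)$, with $\kappa>0$ and $\zeta_0\in\R$, preserves $\wh\tau$ at an interior point and multiplies it by $\kappa^{-1/16}$ at an end-point. If $m=1$ and $\Phi'=h\,(\zeta-\zeta_0)^{1/2}$, then $\wh\tau=h^{-1/24}$. If $m=4$ and
\begin{equation}\label{Phis}
\Phi=\pm i\Big(\frac43\zeta^3+s\zeta\Big),\ s\ge0,\qquad\text{or}\qquad \Phi=\pm\frac{4i}3\Big(\zeta^2+\frac s2\Big)^{3/2},\ s<0,
\end{equation}
then
\begin{equation}\label{Fhat}
\wh\tau=\wh F(s):=F_{TW}(s)\,e^{\max(-s,0)^3/12}.
\end{equation}
\end{prop}

\begin{proof}
Let $\psi=\Phi-\theta$. Then $B[\wh\Psi]=B[G]+2\psi'=O(\zeta^{-3/2})$, so that $\res(\delta\psi\,B[\wh\Psi])=0$. Also $\res\theta\Phi'=\res\theta\psi'$. Therefore
\[
\delta\log\wh\tau=-\res(\delta\Phi\,B[\wh\Psi])+\res(\delta\theta\,\psi'+\theta'\delta\psi),
\]
which is (\ref{dtau}). For $\delta\Phi=v\Phi'$ with a linear function $v$, formulas (\ref{stress}) and (\ref{dtau}) give $\delta\log\wh\tau=-\frac12\res v\tr(\wh\Psi'\wh\Psi^{-1})^2$. The trace is $O(\zeta^{-4})$ at an interior point and $\frac18\zeta^{-2}+O(\zeta^{-3})$ at an end-point. This proves the substitution rule, and with (\ref{norm}) it gives the case $m=1$.

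In both cases (\ref{Phis}) we have $\theta=\pm i(\frac43\zeta^3+s\zeta)$. The model problem is then the RH problem for the Hastings-McLeod solution $u(s)$ of Painlev\'e II, and $(G_1)_{12}=-(G_1)_{21}=u/2i$, see \cite{DZ}, \cite{FIKN}. From (\ref{JMU}) and the Lax equation in $s$,
\[
\partial_s\log\tau=2i(G_1)_{11},\qquad \partial_s^2\log\tau=-4(G_1)_{12}(G_1)_{21}=-u^2 .
\]
By (\ref{norm}) and the substitution rule, $\tau\to1$ as $s\to+\infty$. Hence $\tau=F_{TW}(s)$, see \cite{TW}. Finally, $\res\theta\Phi'=0$ for $s\ge0$. For $s<0$ we have $\psi=\pm i(\frac{s^2}{8\zeta}-\frac{s^3}{96\zeta^3}+\dots)$, and $\res\theta\Phi'=s^3/12$.
\end{proof}

At an interior point the constant term $t_0$ only conjugates $GM_*^{-1}$ by a unitary diagonal matrix. It does not affect $\tau$ or $\wh\tau$.

\section{Uniform Estimates for the Orthogonal Polynomials}\label{estimates}

Let $0\le\chi\le1$ be a cut-off function which equals $1$ on $\supp\mu$ and $0$ outside $\Delta$. We replace the weight in (\ref{ZN}) by $w=\chi e^{-NV}$, and denote by $\Ex$ the expectation in the resulting ensemble. Put
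\[
\nu=\sum_{k=1}^N\delta_{\lambda_k}-N\mu,\qquad \Xi(z)=\int\log|z-x|\,d\nu(x).
\]
Let $P_n$ be the monic orthogonal polynomials, $\|\cdot\|_w$ the norm of $L^2(w)$, and $h_n=\|P_n\|_w^2$. With ${\bf C}\psi(z)=\frac1{2\pi i}\int\frac{\psi(x)dx}{x-z}$, the normalized solution of the RH problem of \cite{FIK} is
\begin{equation}\label{T}
T=\begin{pmatrix}1&0\\0&-2\pi i\,e^{N\ell}/h_{N-1}\end{pmatrix}
\begin{pmatrix}P_Ne^{-Ng}&e^{N(g-\ell)}{\bf C}(P_Nw)\\ P_{N-1}e^{-Ng}&e^{N(g-\ell)}{\bf C}(P_{N-1}w)\end{pmatrix}.
\end{equation}
By the Christoffel-Darboux formula,
\begin{equation}\label{mean}
B[T](z)=2\,\Ex\int\frac{d\nu(x)}{z-x}.
\end{equation}

\begin{prop}\label{apriori}
There is an integer $K$, depending only on $V_0$, with the following property. For $V\in\cB$, large $N$, $z$ in a bounded set and $y=|\Im z|$,
\begin{equation}\label{ap}
|T(z)|\le Cy^{-K},\qquad \Ex\,e^{2|\Xi(z)|}\le Cy^{-K}.
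\end{equation}
The first column of $T_\pm$ is bounded in $L^2(\supp\mu,dx)$. The constants do not depend on $\chi$.
\end{prop}

\begin{proof}
We allow $K$ to increase from line to line.

{\it Step 1.} We show that for every polynomial $P$ of degree at most $N$,
\begin{equation}\label{upper}
|P(z)e^{-Ng(z)}|\le Cy^{-K}e^{-N\ell/2}\|P\|_w .
\end{equation}
By (\ref{Q}) the number of components $I_l$ of $\supp\mu$ is bounded. Take $c_l\in I_l$, and let $\kappa_l$ be the fractional part of $N\mu(I_l)$. Then $\kappa=\sum\kappa_l$ is a bounded integer. Let $g_*$ be the complex logarithmic potential of the uniform probability measure on a fixed closed interval where $Q_0<0$, and put
\[
\Pi(z)=e^{-(\kappa+1)g_*(z)}\prod_l(z-c_l)^{\kappa_l}.
\]
The function $Pe^{-Ng}\Pi$ is single-valued and bounded off $\supp\mu$, and it is $O(1/z)$ at infinity. Its boundary values are at most $Ce^{-N\ell/2}|P|\sqrt w$ in modulus. By Cauchy's formula,
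\begin{equation}\label{cauchy}
|Pe^{-Ng}\Pi|(z)\le\frac{Ce^{-N\ell/2}\|P\|_w}{{\rm dist}(z,\supp\mu)}\,.
\end{equation}
This gives (\ref{upper}). Letting $z\to\infty$ with $P=P_N$ and $P=zP_{N-1}$, we also get $h_N,h_{N-1}\ge ce^{N\ell}$.

{\it Step 2.} For $n=N-1,N$ we construct a monic polynomial $A$ of degree $n$ with
\begin{equation}\label{test}
\|A\|_w\le Ce^{N\ell/2},\qquad |A(z)e^{-Ng(z)}|\ge cy^K .
\end{equation}
Let $z_1,\dots,z_m$, $m=\sum m_j$, be the zeros of $Q$ near $E$. Put $n'=n-m$ and $t(s)=n'\mu((-\infty,s])$. Let $A_0$ be the monic polynomial with one zero at each of the levels $t(s)=\frac12,\frac32,\dots,n'-\frac12$. With ${\rm saw}(t)=\lfloor t+\frac12\rfloor-t$, an integration by parts gives
\begin{equation}\label{saw}
\log|A_0(z)e^{-n'g(z)}|=\Re\int\frac{{\rm saw}(t(s))}{z-s}\,ds .
\end{equation}
Since $|{\rm saw}|\le\frac12$, this is at least $\log y-C$.

Now let $z=x\in\Delta$, so that the integral is a principal value. Let $d$ be the smaller of $\min_l|x-z_l|$ and a small constant. The part $|s-x|>d/2$ contributes at most $\log(1/d)+C$. The interval $|s-x|\le d/2$ either misses $\supp\mu$, and then contributes nothing, or lies in it. In the latter case $|t''/t'|\le C/d$ on this interval by (\ref{Q}). Hence $t'$ varies there by a bounded factor, and
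\[
\frac1{x-s}=\frac{t'(s)}{t(x)-t(s)}+O(1/d).
\]
So, up to $O(1)$, the contribution of the interval is
\[
\int_0^{v_0}\frac{{\rm saw}(t(x)-v)-{\rm saw}(t(x)+v)}{v}\,dv
\]
for some $v_0>0$. The numerator is at most $2v$ and has a bounded primitive. Therefore the integral is bounded above, and $|A_0e^{-n'g}|\le C/d$ on $\Delta$. Since $\Re g$ is locally bounded, $A=A_0\prod_l(z-\Re z_l)$ satisfies $|Ae^{-Ng}|\le C$ on $\Delta$, and (\ref{test}) follows. In particular $h_N,h_{N-1}\le Ce^{N\ell}$.

{\it Step 3.} The bounds on $h_n$ and (\ref{upper}) give both claims about the first column of $T$. For the second column we use $A\,{\bf C}(P_nw)={\bf C}(AP_nw)$, which holds by orthogonality, together with (\ref{test}). Next, the classical formula
\[
\Ex\prod_k|z-\lambda_k|^2=h_N\sum_{n\le N}\frac{|P_n(z)|^2}{h_n}=h_N\sup_{\deg P\le N}\frac{|P(z)|^2}{\|P\|_w^2}
\]
and (\ref{upper}) bound $\Ex e^{2\Xi}$. The same formula for the weight $\wt w(x)=w(x)/|z-x|^2$ gives
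\[
\Big(\Ex\prod_k|z-\lambda_k|^{-2}\Big)^{-1}=\wt\Ex\prod_k|z-\lambda_k|^2\ge\wt h_N\frac{|A(z)|^2}{\|A\|_{\wt w}^2}\ge c\,y^2h_N\frac{|A(z)|^2}{\|A\|_w^2}.
\]
By (\ref{test}) this bounds $\Ex e^{-2\Xi}$.
\end{proof}

\begin{rem}
Inequality (\ref{cauchy}) holds also without the cut-off. It shows that at a fixed distance from $\supp\mu$ the one-point function $w(x)\sum_{n<N}P_n(x)^2/h_n$ is at most $Ce^{-NU(x)}$. By (\ref{Ulow}), under Hypothesis C a cut-off which equals $1$ in a fixed neighborhood of $E$ changes $Z_N$ by a factor $1+O(e^{-cN})$.
\end{rem}

From here to the end of Section \ref{onecut} we assume that $E=[a,b]$, and that $\chi$ is fixed, smooth, and equal to $1$ near $[a,b]$. The support of $\mu$ may still have small gaps and extra cuts near the $x_j$.

Between consecutive points $x_j$ we open thin fixed lenses in which $\Re\phi_0<0$ off $\R$. Near $x_j$ their boundaries are the preimages of the rays of Section \ref{tau} under the map $f_j$ of $V_0$. For other $V$ we bend the rays slightly so that they match. Set
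\begin{equation}\label{S}
S=T\begin{pmatrix}1&0\\\mp e^{2N\phi}&1\end{pmatrix}\ \text{in the lenses, }\pm\Im z>0;\qquad S=T\ \text{elsewhere}.
\end{equation}
Whatever the support of $\mu$ is, $Te^{-N\phi\sigma_3}$ has the jump $\left(\begin{smallmatrix}1&\chi\\0&1\end{smallmatrix}\right)$ on $\R\cap\Omega$. Hence near $x_j$ the function $Se^{-N\phi\sigma_3}$ has exactly the constant jumps of $\Psi\circ f_j$. At the left end-point one has to replace $f_j$ by $-f_j$, conjugate $\Psi$ and $M_*$ by $\sigma_3$, and allow for a factor $(-1)^N$. We suppress these changes in the notation. Finally, let
\[
M(z)=\Big(\frac{z-b}{z-a}\Big)^{\sigma_2/4}.
\]
Then $M_+=M_-J$ on $(a,b)$, $M(\infty)=I$, and $B[M]=0$.

\begin{prop}\label{szego}
Let $N\to\infty$ and $\|V-V_0\|\to0$ in an arbitrary way. Then $SM^{-1}\to I$ and $(SM^{-1})'\to0$, uniformly outside any fixed discs around the $x_j$.
\end{prop}

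The proof is in Appendix \ref{app}. The two corollaries below refer to the same limit. The first one extends Johansson's central limit theorem \cite{J} to our setting.

\begin{cor}\label{clt}
Uniformly for real $\psi$ in a bounded set of functions analytic near $\Delta$,
\[
\log\Ex\,e^{\nu(\psi)}\to\max_\sigma\big(\sigma(\psi)-\cE(\sigma)\big),
\]
where $\sigma$ runs over the measures on $[a,b]$ of mass zero and finite energy.
\end{cor}

\begin{proof}
By (\ref{mean}), $\Ex\nu(\psi)\to0$. The second derivative of $\log\Ex e^{t\nu(\psi)}$ in $t$ is the variance of $\nu(\psi)$ for the potential $V-t\psi/N$, which also tends to $V_0$. In terms of the orthogonal polynomials of that potential, the variance is
\begin{equation}\label{var}
\frac1{2h_{N-1}^2}\iint\Big(\frac{\psi(x)-\psi(y)}{x-y}\Big)^2\big(P_N(x)P_{N-1}(y)-P_{N-1}(x)P_N(y)\big)^2w(x)w(y)\,dx\,dy .
\end{equation}
This is a bilinear expression in the measures $e^{-N\ell}P_N^2w$, $e^{N\ell}h_{N-1}^{-2}P_{N-1}^2w$ and $h_{N-1}^{-1}P_NP_{N-1}w$. Their Cauchy transforms are fixed multiples of $T_{11}T_{12}$, $T_{21}T_{22}$ and $T_{21}T_{12}$. Since $T\to M$ on a contour around $\Delta$, the variance has a limit which depends only on $a,b,\psi$. It is therefore the same as for a quadratic potential, namely $\frac14\sum kc_k^2$, where $c_k$ are the Chebyshev coefficients of $\psi$ on $[a,b]$, see \cite{J}. The maximum in the statement equals $\frac18\sum kc_k^2$.
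\end{proof}

\begin{cor}\label{model}
Let $t$ be bounded, and let $\wh\Psi$ correspond to the phase $(1+t/N)\Phi_j$. Then $\wh\Psi M_*^{-1}\to I$ uniformly on $|\zeta|\ge\rho$, for every $\rho>0$. Moreover,
\begin{equation}\label{shift}
\wh\tau\big((1+t/N)\Phi_j\big)\big/\wh\tau(\Phi_j)\to1 .
\end{equation}
\end{cor}

\begin{proof}
We may assume that $\rho$ is small. The function $H=Me^{t\phi_0\sigma_3}(M_*\circ f_j)^{-1}$ has no jumps near $x_j$ and is $O(|z-x_j|^{-1/2})$. So it is analytic there, and $\det H=1$. As a parametrix for $\Psi$ we take
\[
\big(H^{-1}Se^{-N\phi\sigma_3}\big)\circ f_j^{-1}\ \text{ for }|\zeta|<\rho/2,\qquad M_*e^{-(1+t/N)\Phi_j\sigma_3}\ \text{ for }|\zeta|>\rho/2 .
\]
The ratio of $\Psi$ and the parametrix tends to $I$ at infinity, and it has no jumps inside the circle or on the band. On the circle the mismatch is $H^{-1}Se^{t\phi\sigma_3}(M_*\circ f_j)^{-1}$, which tends to $I$ by Proposition \ref{szego}. On the remaining contours the jump is $I+O(e^{-cN|\zeta|})$, because $q_j$ tends to a monomial. The small norm theory gives the first claim.

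Since $\res\Phi_j\Phi_j'=0$, formula (\ref{dtau}) gives $\partial_t\log\wh\tau=-N^{-1}\res(\Phi_jB[\wh\Psi])$. Up to $O(e^{-cN})$ the residue is an integral over $|\zeta|=2\rho$. There $\Phi_j/N$ is bounded and $B[\wh\Psi]\to B[M_*]=0$. This proves (\ref{shift}).
\end{proof}

\section{Deformation Equation and the Partition Function for a One-Cut $V_0$}\label{onecut}

Fix a small $\rho>0$, and let $C_j$ be the circle $|z-x_j|=\rho$. We may assume that $|f_j|>3\rho/4$ on $C_j$, and that the disc of radius $2\rho$ lies in $D_j$ and meets $\R$ where $\chi=1$. The function $H_j=M(M_*\circ f_j)^{-1}$ is analytic near $x_j$, and it depends analytically on $f_j$.

We first introduce the gluing term. Let $X=(X_j)$ be matrix functions which are analytic and uniformly close to $I$ in $|\zeta|>\rho/2$, with $X_j(\infty)=I$. Let $f=(f_j)$ be maps, not necessarily real, which are normalized as in (\ref{nf}) and close to those of $V_0$. Consider the problem
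\begin{equation}\label{glue}
RH_j=A_j\cdot(X_j\circ f_j)\quad\text{on }C_j,\qquad R(\infty)=I,
\end{equation}
where $A_j$ is analytic inside $C_j$ and $R$ is analytic outside all the circles. For $R$ and $A_jH_j^{-1}$ this is a small norm problem. So it has a unique solution, which is invertible and analytic in $(X,f)$.

\begin{lem}\label{W}
There is an analytic function $\cW(X,f)$ such that, for fixed $f$,
\begin{equation}\label{dW}
\delta\cW=\sum_j\frac1{2\pi i}\oint_{C_j}\tr\big(A_j^{-1}A_j'\cdot(\delta X_j\,X_j^{-1})\circ f_j\big)\,dz .
\end{equation}
Both $\cW$ and its derivative in $f$ are $O(\max_j\sup|X_j-I|)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{cocycle} on each circle. We have $\Lambda(A_j)=0$ by Cauchy's theorem. We have $\Lambda(X_j\circ f_j)=0$ by the same theorem at $\zeta=\infty$, after the change of variable $\zeta=f_j(z)$. Since $\delta H_j=0$, the sum of the $\Lambda(RH_j)$ is the integral over $\bigcup C_j$ of a function which is analytic outside and $O(z^{-3})$. So it vanishes too, and the form (\ref{dW}) is closed. Let $\cW$ be its integral along the segment from $I$ to $X$. The bound on $\cW$ is then clear, and the bound on its derivative in $f$ follows from Cauchy's inequality.
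\end{proof}

Now let $V\in\cB$. Let $\wh\Psi_j$ correspond to $\Phi_j$, and put $R_j=\wh\Psi_jM_*^{-1}$,
\[
\epsilon_N(V)=\frac1N+\max_j\sup_{|\zeta|\ge\rho/8}|R_j-I|,\qquad
X_j(\zeta)=I+\frac1{2\pi i}\oint_{|s|=\rho/4}\frac{R_j(s)\,ds}{\zeta-s}.
\]
We take $\cB$ small and $N$ large. By Proposition \ref{szego} and Corollary \ref{model}, $SM^{-1}$ is then close to $I$ outside the discs of radius $\rho/2$, and $\epsilon_N$ is small on $\cB$. Thus $\cW_N(V)=\cW(X,f)$ is defined and is $O(\epsilon_N(V))$.

\begin{prop}\label{deform}
Along any segment $V=V^{(0)}+t\dot V$ in $\cB$, for almost all $t$,
\begin{equation}\label{deq}
\frac d{dt}\Big[\log\wh Z_N(V)-\sum_j\log\wh\tau(\Phi_j)+\cW_N(V)\Big]=O\big(\epsilon_N(V)\,\|\dot V\|\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\|\dot V\|=1$. By Lemmas \ref{lip} and \ref{normal} all our functions are Lipschitz in $t$, and $\dot\phi$, $\dot f_j$, $\dot q_j$ are bounded uniformly in $N$. The sign $\simeq$ will mean equality up to $O(e^{-cN})$.

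{\it Step 1. Reduction to the circles.} Since $\dot F=\mu(\dot V)$, formula (\ref{mean}) gives
\[
\frac d{dt}\log\wh Z_N=-N\,\Ex\nu(\dot V)=-\frac1{2\pi i}\oint N\dot\phi\,B[S]\,dz ,
\]
where the contour surrounds $\Delta$ and the lenses. We could replace $\dot V/2$ by $\dot\phi$ because their difference is analytic and bounded outside the contour, while $B[S]=O(z^{-2})$.

Outside the discs, $\dot\phi$ and $B[S]$ both change sign across $(a,b)$. On the other contours the jumps of $B[S]$ are exponentially small. Hence
\[
\frac d{dt}\log\wh Z_N\simeq-\sum_j\frac1{2\pi i}\oint_{C_j}N\dot\phi\,B[S]\,dz .
\]
The function $\wt A_j=Se^{-N\phi\sigma_3}(\Psi_j\circ f_j)^{-1}$ is analytic in $|z-x_j|<2\rho$. On $C_j$ we have $S=\wt A_j\mathcal P$ with $\mathcal P=\wh\Psi_j\circ f_j$, and so
\begin{equation}\label{split}
B[S]=B[\mathcal P]+\tr\big(\wt A_j^{-1}\wt A_j'\,\mathcal P\sigma_3\mathcal P^{-1}\big).
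\end{equation}

{\it Step 2. The first term in (\ref{split}).} In the variable $\zeta$ we have $N\dot\phi=\dot\Phi_j+v\Phi_j'$. Here $v=\dot f_j\circ f_j^{-1}$ is analytic and bounded, with a double zero at $0$. On the contour $\wh\Psi_j'\wh\Psi_j^{-1}=M_*'M_*^{-1}+O(\epsilon_N)$, and $M_*'M_*^{-1}$ is either $0$ or $-\sigma_3/4\zeta$. By (\ref{stress}),
\[
\oint v\,\Phi_j'B[\wh\Psi_j]\,d\zeta=\frac12\oint v\tr(\wh\Psi_j'\wh\Psi_j^{-1})^2d\zeta=O(\epsilon_N).
\]
In the term with $\dot\Phi_j$ we move the contour to infinity. By (\ref{dtau}),
\[
-\frac1{2\pi i}\oint\dot\Phi_jB[\wh\Psi_j]\,d\zeta\simeq\frac d{dt}\log\wh\tau(\Phi_j)-\res\dot\Phi_j\Phi_j' .
\]

We claim that the last residue is zero. As $v\Phi_j'^{\,2}$ is analytic, the residue equals $\frac{N^2}{2\pi i}\oint_{C_j}\dot\phi\,\phi'dz$. Take a second potential $\wt V\in\cB$. On the real axis
\[
\wt\phi_\pm=\tfrac12\wt U\mp\pi i\,\wt\mu([x,\infty)),\qquad \phi_\pm'\,dx=\tfrac12dU\pm\pi i\,d\mu .
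\]
Collapse $C_j$ onto its diameter $I_j$ and integrate by parts. At each end of $I_j$ either $U=0$ or $\wt\mu([x,\infty))=0$, the left end-point being treated by reflection. So there are no boundary terms, and by (\ref{stab}),
\[
\oint_{C_j}\wt\phi\,\phi'dz=-\pi i\int_{I_j}(\wt U\,d\mu-U\,d\wt\mu)=O(\|\wt V-V\|^2).
\]
Differentiation at $\wt V=V$ proves the claim. Thus the first term in (\ref{split}) contributes $\frac d{dt}\log\wh\tau(\Phi_j)+O(\epsilon_N)$.

{\it Step 3. The second term in (\ref{split}).} The logarithmic $t$-derivative of $\Psi_j\circ f_j$ is analytic inside $C_j$, and it differs from $\dot{\mathcal P}\mathcal P^{-1}$ by $N\dot\phi\,\mathcal P\sigma_3\mathcal P^{-1}$. So the second term contributes
\begin{equation}\label{second}
\begin{gathered}
-\frac1{2\pi i}\oint_{C_j}\tr\big(\wt A_j^{-1}\wt A_j'\,\dot{\mathcal P}\mathcal P^{-1}\big)\,dz,\\
\dot{\mathcal P}\mathcal P^{-1}=(\dot R_jR_j^{-1})\circ f_j+\dot f_j\cdot(\wh\Psi_j'\wh\Psi_j^{-1})\circ f_j .
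\end{gathered}
\end{equation}
The matrix $\wt A_j^{-1}\wt A_j'$ is bounded. As in Step 2, the part with $\dot f_j$ gives $O(\epsilon_N)$.

Next we replace $R_j$ by $X_j$. The function $\dot R_jR_j^{-1}$ is $O(1/\zeta)$, and it is the sum of a polynomial and $\dot\Phi_j\wh\Psi_j\sigma_3\wh\Psi_j^{-1}$. The polynomial drops out of Cauchy's formula for the domain $|\zeta|>\rho/8$, and therefore $\dot R_j=O(N)$ for $|\zeta|\ge\rho/4$. The difference $R_j-X_j$ is the Cauchy integral of the jumps of $R_j$ in $|\zeta|>\rho/4$, which are analytic and $O(e^{-cN|\zeta|})$. It follows that $R_j\simeq X_j$ and $\dot R_j\simeq\dot X_j$ for $|\zeta|\ge\rho/2$.

The functions $SM^{-1}$ and $\wt A_j$ satisfy (\ref{glue}) with $R_j$ in place of $X_j$, and the other jumps of $SM^{-1}$ are exponentially small. Comparing the two problems on slightly larger circles, we get $\wt A_j\simeq A_j$ and $\wt A_j'\simeq A_j'$ on $C_j$. By Lemma \ref{W}, the sum of the integrals (\ref{second}) is $-\frac d{dt}\cW_N+O(\epsilon_N)$. Proposition \ref{deform} follows.
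\end{proof}

As the initial condition for (\ref{deq}) we use the known asymptotics for a one-cut regular potential with support $[a,b]$ (\cite{BWW}, \cite{Ch}; we quote it in the form given in \cite[Section 1.2]{CFWW}):
\begin{equation}\label{regular}
\begin{gathered}
\wh Z_N(V)=c_{a,b}\,N^{-1/12}|Q'(a)Q'(b)|^{-1/48}\big(1+O(N^{-1})\big),\\
c_{a,b}=e^{\zeta_R'(-1)}\Big(\frac{b-a}4\Big)^{-1/8},
\end{gathered}
\end{equation}
where $\zeta_R$ is the Riemann zeta function.

\begin{theo}\label{oneband}
Suppose that $E=[a,b]$. If $N\to\infty$ and $\|V-V_0\|\to0$, then
\[
{\mathcal R}_N(V):=\log\wh Z_N(V)-\log c_{a,b}-\sum_j\log\wh\tau(\Phi_j)\to0 .
\]
\end{theo}

\begin{proof}
We first find one-cut regular polynomials $V_1$ with support $[a,b]$ arbitrarily close to $V_0$. We have $\phi_0'=h_0\sqrt{(z-a)(z-b)}$, and all zeros of $h_0$ in $\overline\Omega$ have even multiplicity. So $h_0$ is the square of a function which is analytic on $\overline\Omega$ and real on $\R$. Approximate that function by a real polynomial $P$, and put $h=c(P^2+\eta)$ with a small $\eta>0$. Choose $c$ so that $d\mu_1=\pi^{-1}h\sqrt{(b-x)(x-a)}\,dx$ has mass one. Then
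\[
\frac12V_1'(z)=h(z)\sqrt{(z-a)(z-b)}+\int\frac{d\mu_1(x)}{z-x},\qquad V_1(a)=V_0(a),
\]
defines a regular polynomial with equilibrium measure $\mu_1$. Its derivative is close to $V_0'$ on $\partial\Omega$, so $\|V_1-V_0\|$ is small.

For $V_1$ the zeros of $q_j$ are nonreal and of even multiplicity, except for a simple zero at $0$ when $x_j$ is an end-point. Hence $\Phi_j$ is $N$ times a regular $\theta$. At an end-point $q_j'(0)=|Q'(x_j)|$. By (\ref{norm}) and (\ref{regular}),
\begin{equation}\label{base}
{\mathcal R}_N(V_1)=O(N^{-1}).
\end{equation}

Let $\delta>0$. By Corollary \ref{model} there is a ball around $V_0$ on which $\epsilon_N\le\delta$ for all large $N$. Take $V_1$ in this ball and integrate (\ref{deq}) from $V_1$ to $V$. This gives $\limsup|{\mathcal R}_N(V)|\le C\delta$, where $C$ does not depend on $\delta$.
\end{proof}

\section{Partition Function for an Arbitrary $V_0$}\label{general}

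For $\mathbf d\in\R^p$ with $\sum d_i=0$ define the quadratic form
\[
\cQ(\mathbf d)=\min\{\cE(\sigma):\ \supp\sigma\subset E,\ \sigma(E_i)=d_i,\ i=1,\dots,p\}.
\]
The signed measures $\sigma$ are required to be nonatomic and of finite energy on the intervals. Recall that $\cE$ omits the self-energy of the atoms at the isolated points. Let $\Theta=\sum e^{-\cQ(\mathbf d)}$, where $\mathbf d$ runs over the integer vectors with $\sum d_i=0$ which vanish at the isolated points. Put
\begin{equation}\label{const}
{\mathcal C}=\frac1\Theta\,\prod_ic_{a_i,b_i}\prod_{i<l}\left(\frac{(a_l-a_i)(b_l-b_i)}{(b_l-a_i)(a_l-b_i)}\right)^{1/8},
\end{equation}
the products being over the intervals of $E$. We can now state the main theorem.

\begin{theo}\label{main}
Let $V_0$ be any real analytic potential satisfying (\ref{growth}). Let $L\ge K$ be fixed, where $K=K(V_0)$ is the integer of Proposition \ref{apriori}. Then, under Hypothesis C,
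\begin{equation}\label{mainf}
\begin{aligned}
Z_N(V)={}&N!\,(2\pi)^Ne^{-N^2F(V)}\;{\mathcal C}\prod_{x_j\in\supp\mu_0}\wh\tau(\Phi_j)\\
&\times\sum_{\mathbf n}e^{-\cQ(\mathbf n-\mathbf N)}\prod_{E_i=\{x_j\}}\wh\tau_{n_i}(\Phi_j)\;\big(1+o(1)\big).
\end{aligned}
\end{equation}
Here $\mathbf N=(N_1,\dots,N_p)$. The sum is over the vectors of nonnegative integers such that $\sum n_i=N$, and $|n_i-N_i|\le L$ whenever $E_i$ is a point.
\end{theo}

\begin{proof}
{\it Step 1. Splitting.} Near the intervals we take a fixed smooth cut-off. Near an isolated point $x_j$ we take for $\chi$ the indicator of $|x-x_j|\le r$. We let $r=r_N\to0$ so slowly that $\chi=1$ on $\supp\mu$ and that the cut-off changes $Z_N$ by a factor $1+o(1)$.

By the definition of $U$, the integrand in (\ref{ZN}) equals $\exp(-N^2F(V)-\cE(\nu)-N\sum U(\lambda_k))$. Let $\nu_i$ be the restriction of $\nu$ to $\Delta_i$. Let $n_i$ be the number of the $\lambda_k$ in $\Delta_i$, and $d_i=n_i-N_i$. Then
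\begin{equation}\label{decouple}
\wh Z_N=\sum_{\mathbf n}\int e^{{\mathcal I}(\nu)}\prod_id{\mathfrak m}_{i,n_i},\qquad
{\mathcal I}(\nu)=\sum_{i\ne l}\iint\log|x-y|\,d\nu_i(x)d\nu_l(y),
\end{equation}
where the sum is over all $\mathbf n$ with $\sum n_i=N$, and
\[
d{\mathfrak m}_{i,n}=\frac{e^{-\cE(\nu_i)}}{(2\pi)^nn!}\prod_{k=1}^n\chi(\lambda_k)e^{-NU(\lambda_k)}d\lambda_k\quad\text{on }\Delta_i^n .
\]
We identify $\nu_i$ with its Cauchy transform, with the topology of locally uniform convergence off $\Delta_i$. Let $|\nu|$ be the largest value of the moduli of these transforms on fixed contours around the $\Delta_i$. At an isolated point we take $\Delta_i$ and the contour inside $D_j$. Then ${\mathcal I}$ is continuous, $|{\mathcal I}(\nu)|\le C|\nu|^2$, and $|d_i|\le C|\nu|$.

{\it Step 2. Tightness.} The function $\Xi$ is harmonic off $\supp\chi$, and by (\ref{ap}),
\begin{equation}\label{Xi}
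\Ex\max\Big(|\Xi(z)|-\frac K2\log\frac1y,\,0\Big)\le C .
\end{equation}
Since $\log y$ is locally integrable, the interior estimates for harmonic functions give $\Ex|\nu|\le C$.

Let $E_i=\{x_j\}$, and consider the circle $|z-x_j|=2r$. On it the potential of $\nu-\nu_i$ is $O(|\nu|)$. The potential of $\nu_i$ has mean value $d_i\log2r$ and Fourier coefficients $-\nu_i((x-x_j)^k)/(2k(2r)^k)$, $k\ge1$. So (\ref{Xi}) shows that $|d_i|\le K$ with probability tending to one, and that
\[
\Ex\,|\nu_i((x-x_j)^k)|\le Ck(2r)^k\log(1/r),\qquad k\ge1 .
\]
For a small fixed $\rho$ put $\|\sigma\|_*^2=\sum_{k\ge0}\rho^{-2k}\sigma((x-x_j)^k)^2$. We conclude that
\begin{equation}\label{point}
\|\nu_i-d_i\delta_{x_j}\|_*\to0\quad\text{in probability}.
\end{equation}

In the next two steps we study ${\mathfrak m}_{i,n}$ when $n-N_i$ converges to a limit $d$.

{\it Step 3. An interval.} The measure $\bar\mu=(N/N_i)\mu|_{\Delta_i}$ is the equilibrium measure on $\Delta_i$ of
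\[
W(x)=\frac N{N_i}\Big(V(x)-2\int_{\Delta\setminus\Delta_i}\log|x-y|\,d\mu(y)\Big).
\]
This potential converges on $\Omega_i$ to one whose set $E$ is $[a_i,b_i]$. Its local phases for $n$ eigenvalues are $(n/N_i)\Phi_j$. Put $\bar\nu=\sum\delta_{\lambda_k}-n\bar\mu$, so that $\nu_i=\bar\nu+d_i\bar\mu$. Expanding the energy, we find that for analytic $\psi$,
\[
\int e^{\nu_i(\psi)}d{\mathfrak m}_{i,n}=\wh Z_n(W)\,e^{d_i\bar\mu(\psi)-d_i^2\cE(\bar\mu)}\;\Ex_W\,e^{\bar\nu(\psi+d_iW)} .
\]
By Theorem \ref{oneband} and (\ref{shift}),
\[
\wh Z_n(W)\sim c_{a_i,b_i}\prod_{x_j\in E_i}\wh\tau(\Phi_j).
\]
In the limit, $W$ is twice the logarithmic potential of $\bar\mu$ on $E_i$, up to a constant. So by Corollary \ref{clt} the logarithm of the product of the other two factors tends to the maximum of $\sigma(\psi)-\cE(\sigma)$ over the measures of mass $d$ on $E_i$.

Let $\omega_i$ be the arcsine law on $E_i$. Let $\xi_i$ be the centered Gaussian field of mass zero on $E_i$ whose Chebyshev moments are independent, with variances $k/4$. Its formal density is $e^{-\cE(\xi_i)}$. The potential of $\omega_i$ is constant on $E_i$, so the exponential of the above maximum is
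\[
\Big(\frac{b_i-a_i}4\Big)^{d^2}\,\Ex\,e^{(\xi_i+d\omega_i)(\psi)} .
\]
Tightness of $\nu_i$ under ${\mathfrak m}_{i,n}/\wh Z_n(W)$ follows from Step 2 applied to $W$, Corollary \ref{clt} and the Cauchy-Schwarz inequality. Hence this measure converges weakly to $((b_i-a_i)/4)^{d^2}$ times the law of $\xi_i+d\omega_i$.

{\it Step 4. An isolated point.} Let $E_i=\{x_j\}$, and let $\sigma$ be the image of $N\mu|_{\Delta_i}$ under $f_j$. The function $\Phi_j+\int\log(\zeta-s)\,d\sigma(s)$ has no jump on $\R$, so by (\ref{series}) it is the polynomial $\theta$. Since $\Re\Phi_j=0$ on $\supp\sigma$, it follows that $-\cE(\sigma)=\sigma(\theta)=-\res\theta\Phi_j'$. In the variables $\zeta_k=f_j(\lambda_k)$ we therefore have
\[
d{\mathfrak m}_{i,n}=e^{{\mathcal K}(\nu_i)}\,\frac{e^{-\res\theta\Phi_j'}}{(2\pi)^nn!}\prod_{k<l}(\zeta_k-\zeta_l)^2\prod_k\chi(\lambda_k)e^{-2\theta(\zeta_k)}d\zeta_k,
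\]
where
\[
{\mathcal K}(\nu_i)=-\iint\log\frac{f_j(x)-f_j(y)}{x-y}\,d\nu_i(x)d\nu_i(y).
\]
The diagonal is included in ${\mathcal K}$, and it accounts for the Jacobian. Note that ${\mathcal K}(d\delta_{x_j})=0$, because $f_j'(x_j)=1$.

The cut-off is negligible in the integral (\ref{taun}). Indeed, for $\deg P<n$ and $|\zeta|\ge2\eta$ we have $|P(\zeta)|^2\le\eta^{-1}(C|\zeta|/\eta)^{2n}\int_{-\eta}^\eta|P|^2$. So the one-point function of (\ref{taun}) is at most
\[
\eta^{-1}(C|\zeta|/\eta)^{2n}\exp\Big(2\max_{[-\eta,\eta]}\theta-2\theta(\zeta)\Big).
\]
Here $n=o(N)$, and $\theta/N$ tends to a positive multiple of $\zeta^{m_j/2+1}$. Hence the integral of this bound over $|\zeta|\ge2\eta$ tends to zero for each $\eta>0$. Thus, if $r\to0$ slowly enough,
\[
{\mathfrak m}_{i,n}=(1+o(1))\,\wh\tau_n(\Phi_j)\,e^{{\mathcal K}(\nu_i)}\,{\mathbb P}_n,
\]
where ${\mathbb P}_n$ is the orthogonal polynomial ensemble with the weight $\chi e^{-2\theta}$. We claim that (\ref{point}) holds also under ${\mathbb P}_n$.

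Write $\nu_i=\bar\nu_n+\xi$, where $\bar\nu_n$ is the mean under ${\mathbb P}_n$. For any weight on an interval of length $O(r)$ we have $h_n/h_{n-1}=O(r^2)$. By (\ref{var}), the variance of $\nu_i(\psi)$ is then at most $Cr^2{\rm Lip}(\psi)^2$. Applying this to the weights multiplied by $e^{t\psi}$, we get $\Ex_ne^{\xi(\psi)}\le\exp(Cr^2{\rm Lip}(\psi)^2)$. So the variables $\rho^{-k}\xi((x-x_j)^k)$ are subgaussian, and the sum of their variance bounds is $O(r^2)$. By convexity,
\begin{equation}\label{subg}
\Ex_n\exp\big(c\,r^{-2}\|\xi\|_*^2\big)\le2 .
\end{equation}

It remains to locate the mean. In the full ensemble, condition on $n_i=n$ and on the eigenvalues outside $\Delta_i$. The conditional law has a density proportional to $e^{{\mathcal K}(\nu_i)+\nu_i(\psi)}$ with respect to ${\mathbb P}_n$, where $\psi$ is analytic and $O(|\nu-\nu_i|)$ near $x_j$. Put $\beta=1+\|\bar\nu_n\|_*+|\nu-\nu_i|$. After we drop the terms which do not contain $\xi$, the exponent is at most $C(\beta\|\xi\|_*+\|\xi\|_*^2)$. The normalizing constant is at least $1/2$, by Jensen's inequality and (\ref{subg}). On the event $\|\xi\|_*>\delta\beta$ the exponent is at most $C(1+\delta^{-1})\|\xi\|_*^2$. By (\ref{subg}), the conditional probability of this event tends to zero uniformly, for each $\delta>0$.

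Let $n^*$ be the most probable value of $n_i$, and $d^*=n^*-N_i$. By Step 2 its probability is bounded below and $|d^*|\le K$. So for large $N$ there is a configuration with $n_i=n^*$, $|\nu|\le C$, $\|\xi\|_*\le\delta\beta$ and $\|\nu_i-d^*\delta_{x_j}\|_*\le\delta$. As $\delta$ is arbitrary, $\|\bar\nu_{n^*}-d^*\delta_{x_j}\|_*\to0$. Finally, $\bar\nu_{n+1}-\bar\nu_n$ is a probability measure on $|x-x_j|\le r$, given by the square of an orthonormal polynomial. So $\bar\nu_n\to d\delta_{x_j}$ whenever $n-N_i\to d$, and the claim is proved. We put $\xi_i=0$ and $\omega_i=\delta_{x_j}$.

{\it Step 5. Passage to the limit.} Let $\Sigma_N$ be the sum of the products $\prod\wh\tau_{n_i}(\Phi_j)$ over the allowed values of the $n_i$ at the isolated points. Let $\Pi_N=\prod c_{a_i,b_i}\prod\wh\tau(\Phi_j)$. It suffices to prove (\ref{mainf}) along a subsequence of any given subsequence. So we may assume that the fractional parts of the $N_i$ converge, that the allowed values of $n_i-\lfloor N_i\rfloor$ at the isolated points do not depend on $N$, and that each ratio $\prod\wh\tau_{n_i}(\Phi_j)/\Sigma_N$ has a limit $\pi(\mathbf d)$. Here $\mathbf d=\lim(\mathbf n-\mathbf N)$.

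Let $\chi_A(\nu)$ be continuous functions of $|\nu|$ which increase with $A$, equal $1$ for $|\nu|\le A$, and vanish for $|\nu|\ge2A$. Insert $\chi_A$ in (\ref{decouple}), and keep only the terms with $|d_i|\le L$ at the isolated points. By Step 2 this multiplies $\wh Z_N$ by a factor between $1-C/A-o(1)$ and $1$. A bounded number of terms remain, and their integrands are bounded and continuous. By Steps 3 and 4 their sum, divided by $\Pi_N\Sigma_N$, tends to
\[
\sum_{\mathbf d}\pi(\mathbf d)\prod_i\Big(\frac{b_i-a_i}4\Big)^{d_i^2}\;\Ex\,(\chi_Ae^{\mathcal I})\Big(\sum_i(\xi_i+d_i\omega_i)\Big).
\]

Let $A\to\infty$ and use monotone convergence. We have ${\mathcal I}(\nu)=\sum\cE(\nu_i)-\cE(\nu)$. In the Chebyshev basis the matrix of ${\mathcal I}$ decays exponentially, and $\cE$ is positive definite on distributions of mass zero. Hence ${\mathcal D}=\Ex\exp{\mathcal I}(\sum\xi_i)$ is finite. It depends only on the intervals. Completing the square in the Gaussian integral, we obtain
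\[
\frac{\wh Z_N}{\Pi_N\Sigma_N}\to{\mathcal D}\sum_{\mathbf d}\pi(\mathbf d)\,e^{-\cQ(\mathbf d)} .
\]
The series has Gaussian tails and a positive sum. This is (\ref{mainf}) with ${\mathcal D}\prod c_{a_i,b_i}$ in place of ${\mathcal C}$.

{\it Step 6. The constant.} For one interval ${\mathcal D}=\Theta=1$. Suppose that there are $k\ge2$ intervals, and put $y(z)=\prod\sqrt{(z-a_i)(z-b_i)}$. Let $h$ be the monic polynomial of degree $k-1$ such that $hy$ has zero integral over each gap. It has exactly one zero in each gap. For a suitable $c>0$, the polynomial part of $2chy$ is therefore the derivative of a regular potential whose support consists of our intervals.

For a regular potential, \cite[Theorem 1.1]{CFWW} states in our notation that
\[
\wh Z_N\sim\Theta\,{\mathcal C}\;\frac{\vartheta(N\boldsymbol\Omega)}{\vartheta(0)}\prod_j\big(N|Q'(x_j)|^{1/2}\big)^{-1/24}.
\]
Here $\vartheta$ is the Riemann theta function of the curve $y$, and the entries of $N\boldsymbol\Omega$ are partial sums of the $N_i$. The last product is $\prod\wh\tau(\Phi_j)$ by Proposition \ref{tauhatprop}. By Dirichlet's theorem there is a subsequence along which all $N_i$ approach integers. Along it $\vartheta(N\boldsymbol\Omega)\to\vartheta(0)$ and $\sum e^{-\cQ(\mathbf n-\mathbf N)}\to\Theta$. Comparison with Step 5 gives ${\mathcal D}\prod c_{a_i,b_i}={\mathcal C}$. This completes the proof of Theorem \ref{main}.
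\end{proof}

\begin{rem}
A double scaling limit is the special case in which the phases $\Phi_j(N^{-2/(m_j+2)}\zeta)$ converge, apart from the constant terms at interior points and, at isolated points, with $N_i$ bounded and up to a constant. By Proposition \ref{tauhatprop}, an end-point then contributes the power $N^{-1/(8(m_j+2))}$ and an interior point contributes no power of $N$. For two end-points with $m_j=4k+1$ this gives the term $-\frac{\log N}{4(4k+3)}$ found in \cite{DDL}.
\end{rem}

\section{Tracy-Widom Asymptotics beyond the Double Scaling Limit}\label{beyond}

Let $x_j$ be an interior point with $m_j=4$, that is, a quadratic zero of the density of $\mu_0$. There are two possibilities for $V$ close to $V_0$.

If $\supp\mu$ has no gap near $x_j$, then $\Phi_j'=\pm ih$, where $h$ is a quadratic polynomial which is nonnegative on $\R$. Let $p_j$ be the zero of $Q$ near $x_j$ with $\Im p_j\ge0$.

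If there is a gap, then its ends are zeros of $Q$. The function $U$ has a maximum at a point $p_j$ of the gap, and this is a double zero of $Q$. These are all four zeros. Since $\res\Phi_j'=0$, the point $f_j(p_j)$ is the midpoint of the image of the gap.

In both cases an affine change of $\zeta$ brings $\Phi_j$ to the form (\ref{Phis}), up to the constant term. The critical values of the two functions (\ref{Phis}) are $-\frac13s^{3/2}$ and $\frac{\sqrt2}3|s|^{3/2}$. By Proposition \ref{tauhatprop}, $\wh\tau(\Phi_j)=\wh F(s_j)$, where
\begin{equation}\label{sj}
s_j=\begin{cases}\big(-3N\Re\phi(p_j)\big)^{2/3}&\text{if there is no gap near }x_j,\\[1mm]
-\big(3N\Re\phi(p_j)/\sqrt2\,\big)^{2/3}&\text{if there is a gap.}\end{cases}
\end{equation}

\begin{theo}\label{TW}
Suppose that $E=[a,b]$, that $m_j=1$ at the end-points, and that $m_j=4$ at the interior points. Then, under Hypothesis C,
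\[
\wh Z_N(V)=\frac{c_{a,b}}{N^{1/12}|Q_0'(a)Q_0'(b)|^{1/48}}\prod_{a<x_j<b}\wh F(s_j)\;\Big(1+O\big(N^{-1/3}+\|V-V_0\|^{1/2}\big)\Big).
\]
\end{theo}

\begin{proof}
Put $\delta=\|V-V_0\|$. At an end-point $q_j=c(\zeta-\zeta_0)$, with $c=|Q_0'(x_j)|+O(\delta)$ and $\zeta_0=O(\delta)$. So $\wh\tau(\Phi_j)=(N\sqrt c)^{-1/24}$, and we have to show that ${\mathcal R}_N(V)=O(N^{-1/3}+\delta^{1/2})$.

Let us estimate $\epsilon_N(V)$. At an end-point the model problem is solved by Airy functions, and $R_j-I=O(N^{-1}+|\zeta_0|)$. At an interior point let $w$ be the variable in which $\Phi_j$ has the form (\ref{Phis}). Then $|w|\ge cN^{1/3}$ for $|\zeta|\ge\rho/8$.

If $s\ge-C$, then $R_j-I=O(1/w)$ uniformly. For bounded $s$ this follows from solvability. For large positive $s$ the problem has small norm, once the rays are moved a unit distance away from the origin.

If $s\to-\infty$, put $w=\sqrt{|s|/2}\,v$. Then $\Phi$ is the $g$-function of the steepest descent analysis of \cite{DZ}, with lenses along the real half-lines $|v|>1$ and Airy parametrices at $v=\pm1$. For large $|v|$ that analysis gives, up to the conjugation caused by $t_0$,
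\[
R_j=\big(I+O(|s|^{-3/2}/v)\big)\Big(\frac{v+1}{v-1}\Big)^{\sigma_2/4}=I+O(1/v).
\]
For $|\zeta|\ge\rho/8$, $|1/v|$ is at most a constant times the length of the gap. This length is $O(\delta^{1/2})$, because the coefficients of $q_j$ are Lipschitz in $V$.

Thus $\epsilon_N(V)=O(N^{-1/3}+\delta^{1/2})$. Moreover, $\epsilon_N(V)=O(N^{-1/3})$ if $\supp\mu=[a,b]$.

Fix $V_1\in\cB$ as in the proof of Theorem \ref{oneband}. On the segment from $V_1$ to $V_0$ the equilibrium measures are convex combinations of $\mu_1$ and $\mu_0$, so their support is $[a,b]$. Integrate (\ref{deq}) along this segment and then from $V_0$ to $V$. Together with (\ref{base}) this gives the required bound.
\end{proof}

We turn to the family (\ref{quartic}). For $t>1$ we have, by \cite{BI2},
\[
\log\big(Z_N(t)/Z_N^{\rm Gauss}\big)=-N^2F^{(0)}(t)-F^{(2)}(t)+O(N^{-2}).
\]
Both coefficients continue analytically through $t=1$, and the regular factor in (\ref{BI}) is $Z_N^{\rm reg}(t)=\exp(-N^2F^{(0)}(t)-F^{(2)}(t))$. Put
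\[
r(v)=\frac{1+v+\sqrt{(1+v)^2+3}}3 ,
\]
so that $r(v)^2=1+v+\frac38v^2+O(v^3)$. Let ${\mathcal G}(v)=0$ for $v\le0$, and
\begin{equation}\label{G}
{\mathcal G}(v)=2\int_0^v(v-y)\big(r(y)^2-1-y\big)\,dy=\frac{v^4}{16}+O(v^5),\qquad v>0 .
\end{equation}

\begin{theo}\label{range}
Let $x=2^{2/3}N^{2/3}(t-1)$. Uniformly for large $N$ and for $t$ in a neighborhood of $1$,
\begin{equation}\label{rangef}
\frac{Z_N(t)}{Z_N^{\rm Gauss}Z_N^{\rm reg}(t)}=F_{TW}(x)\,e^{-N^2{\mathcal G}(1-t)}\Big(1+O\big(N^{-1/3}+|t-1|^{1/2}\big)\Big).
\end{equation}
In particular, as $N\to\infty$ and $t\to1$, the left side is asymptotic to $F_{TW}(x)$ if and only if $\max(1-t,0)=o(N^{-1/2})$. If $N^{1/2}(1-t)\to c>0$, it is asymptotic to $e^{-c^4/16}F_{TW}(x)$. On a bounded interval of $x$ the error is $O(N^{-1/3})$ and is not uniformly $o(N^{-1/3})$.
\end{theo}

\begin{proof}
Put $v=1-t$. The substitution $z\to\sqrt t\,z$ turns (\ref{quartic}) into $z^4/4-(1+v)z^2$. It adds $\frac12\log t$ to $F$ and does not change the values of $\phi$. For the new potential, with $r=r(v)$,
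\[
\phi'=\tfrac12(z^2+r^{-1}-r)\sqrt{z^2-4r},\quad v\le0;\qquad
\phi'=\tfrac12z\sqrt{(z^2-2-2v)^2-4},\quad v\ge0 .
\]
The second moment of $\mu$ is $-dF/dv$. It equals $r^3+r$ for $v\le0$, with derivative $2r^2$, and it equals $2+2v$ for $v\ge0$. So for $v>0$ the energy $F$ exceeds its analytic continuation from $v<0$ by
\[
2\int_0^v(v-y)(r(y)^2-1)\,dy=\frac{v^3}3+{\mathcal G}(v),\qquad\text{and}\qquad \frac{N^2v^3}3=\frac{|x|^3}{12}.
\]
Formula (\ref{regular}), applied to $z^2$ and to $V(z;t)$ with $t>1$, identifies $F^{(0)}$ and $F^{(2)}$. By continuity, $e^{\zeta_R'(-1)-F^{(2)}(1)}=c_{a,b}|Q_0'(a)Q_0'(b)|^{-1/48}$. Hence Theorem \ref{TW} gives (\ref{rangef}) with an additional factor $\wh F(s)/\wh F(x)$, where $s$ is defined by (\ref{sj}) at the point $0$.

From the formulas for $\phi'$, the critical value $\Re\phi(p_j)$ equals $-\frac23|v|^{3/2}(1+O(v))$ for $v<0$, and $\frac13(2v)^{3/2}(1+O(v))$ for $v>0$. Thus $s=x(1+O(v))$. The asymptotics of $F_{TW}$ at $\pm\infty$ \cite{TW} give $(\log\wh F)'(s)=O(1/(1+|s|))$. So the additional factor is $1+O(v)$. This proves (\ref{rangef}), and the next two statements follow from (\ref{G}).

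Finally, let $x$ be bounded. By (\ref{deq}) and the estimates above, the logarithm of the last factor in (\ref{rangef}) is $c_N-\cW_N+O(N^{-2/3})$, where $c_N$ does not depend on $x$. At the end-points $X_j-I=O(N^{-2/3})$. At the point $0$ we have $X_j=I+X^{(1)}\zeta^{-1}+O(N^{-2/3})$, with $X^{(1)}=O(N^{-1/3})$. Here $t_0=-\pi N/2$ and $\zeta=(4/N)^{1/3}(1+O(v))\,w$, so that
\[
\tr\big(\sigma_2X^{(1)}\big)=(-1)^N(4/N)^{1/3}u(x)+O(N^{-1}).
\]
Also $H_j^{-1}H_j'(0)=-\sigma_2/4$. Hence (\ref{dW}) gives
\[
-\cW_N=(-1)^N2^{-4/3}N^{-1/3}u(x)+O(N^{-2/3}).
\]
Since $u$ is not constant on any interval, the error is not uniformly $o(N^{-1/3})$.
\end{proof}

\appendix
\section{The Proof of Proposition \ref{szego}}\label{app}

Put $R=SM^{-1}$. It suffices to show that every sequence with $N\to\infty$ and $V\to V_0$ has a subsequence along which $R\to I$ and $R'\to0$.

{\it Step 1.} ({\it The jumps.}) Remove discs of an arbitrarily small fixed radius around the $x_j$, and let $V$ be close enough to $V_0$. The rest of $[a,b]$ lies in $\supp\mu$, with a density bounded below. On the rest of $\Delta\setminus[a,b]$ we have $U\ge c$. Outside the discs, $\Re\phi\le0$ in the lenses and $\Re\phi\le-c$ on their boundaries.

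Hence, outside the discs, $R$ has no jump on $(a,b)$. The other jumps of $S$ there are
\[
\begin{pmatrix}1&0\\e^{2N\phi}&1\end{pmatrix}\ \text{on the lens boundaries},\qquad
\begin{pmatrix}1&\chi e^{-NU}\\0&1\end{pmatrix}\ \text{on }\R\setminus[a,b].
\]
They are exponentially close to $I$, together with their derivatives. By (\ref{ap}) and (\ref{S}), $|R|\le Cy^{-K-1}$ on bounded sets outside the discs, where $C$ does not depend on the radius of the discs.

{\it Step 2.} ({\it Compactness.}) We use the following fact. Let $\psi$ be analytic in a closed disc of radius $\delta$ with a real center $x$, and let $|\psi|\le y^{-k}$ there. Then $|\psi|\le C_k\delta^{-k}$ in the disc of radius $\delta/2$. To see this, apply the maximum principle to $((z-x)^2-\delta^2)^k\psi(z)$, and note that $|(z-x)^2-\delta^2|=2\delta y$ on the circle.

This bounds $R$ near every point of $(a,b)$ other than the $x_j$. Near a point of $\R\setminus[a,b]$ it bounds the first column of $S$, which is analytic there. The additive jump of the second column is then smooth and exponentially small. After we subtract its Cauchy integral, the same fact bounds the second column. Near infinity we use the maximum principle.

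Thus, locally off the $x_j$, $R$ is the sum of a bounded analytic function and of a function which is exponentially small together with its derivative. By Montel's theorem a subsequence converges, with its derivative, to a function $R_\infty$. The limit is analytic on the sphere minus the $x_j$, and $R_\infty(\infty)=I$. It satisfies $|R_\infty|\le Cy^{-K-1}$. By the same fact, $R_\infty=O(|z-x_j|^{-K-1})$ near $x_j$. So $R_\infty$ is rational.

{\it Step 3.} ({\it Absence of poles.}) Let $\Gamma$ be a compact subset of $(a,b)\setminus\{x_j\}$ consisting of finitely many intervals. On $\Gamma$ the first column of $T_+$ is $S_+(1,\ e^{2N\phi_+})^{T}$. The function $\phi_+$ is purely imaginary there, and its derivative converges to a function without zeros. So the cross term in the squared norm tends to zero after integration. By Proposition \ref{apriori},
\[
\int_\Gamma\tr\big(R_\infty M_+(R_\infty M_+)^*\big)\,dx=\lim\int_\Gamma\big(|T_{11+}|^2+|T_{21+}|^2\big)\,dx\le C,
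\]
where $C$ does not depend on $\Gamma$. Hence $R_\infty M_+\in L^2(a,b)$. Since also $M_+^{-1}\in L^2(a,b)$, we get $R_\infty\in L^1(a,b)$. A rational function which is integrable on $[a,b]$ has no poles there. Therefore $R_\infty=I$, which proves Proposition \ref{szego}.

\end{document}
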